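\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{assumption}{}
\renewcommand{\theassumption}{A\arabic{assumption}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\dH}{d_{\mathrm H}}
\newcommand{\Lap}{\mathsf{L}}

\title{Diffusions observed with noise: asymptotic equivalence for a state-dependent volatility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a scalar diffusion whose drift and diffusion coefficient $\sigma$ are unknown functions of the state, observed at $n$ times in $[0,1]$ with Gaussian errors. When the volatility is a deterministic function of time, Rei\ss{} proved that such data are asymptotically equivalent, in the sense of Le Cam, to the signal $\sqrt{2\sigma}$ in Gaussian noise of level $n^{-1/4}$. We establish the corresponding result when the volatility is driven by the hidden process itself, so that the data are neither Markovian nor conditionally Gaussian. The approximating experiment is a Gaussian regression on $\sqrt{2\sigma}$, with design points drawn from the path of the diffusion. The equivalence is global, and it holds over H\"older balls of order $\beta$ for $\sigma$ if and only if $\beta>1$.

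To identify the information in the data, we freeze the coefficient at a lagged surrogate of the hidden state, as is done for partially observed kinetic systems. A dimension-free martingale embedding then yields the Gaussian approximation.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about nonparametric inference for a diffusion that can only be measured with error. Such data are common. In finance, transaction prices differ from the efficient price by microstructure noise. In microscopy, the position of a molecule is recorded up to a localization error. In both cases the main object of interest is the diffusion coefficient, and it typically varies with the state of the process.

We work with the model
\begin{equation}\label{eq:model}
\begin{cases}
dX_t=b(X_t)\,dt+\sigma(X_t)\,dW_t,& X_0=0,\quad t\in[0,1],\\
Y_i=X_{i/n}+\varepsilon_i,& i=1,\dots,n,
\end{cases}
\end{equation}
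where $W$ is a Brownian motion and the $\varepsilon_i$ are independent standard normal variables, independent of $W$. Only $Y=(Y_1,\dots,Y_n)$ is observed, and the functions $b$ and $\sigma$ are unknown.

The likelihood of \eqref{eq:model} is that of a nonlinear filtering problem and has no usable closed form. One would therefore like to replace the experiment by a simple one that is close to it in Le Cam's distance. All decision problems with bounded loss then have the same asymptotic risks in the two experiments.

\subsection{Previous literature}

Nonparametric asymptotic equivalence starts with Brown and Low \cite{BL} and Nussbaum \cite{Nus}. For noisy high-frequency data the reference result is due to Rei\ss{} \cite{Reiss}. If $dX_t=\sigma(t)\,dW_t$ with a deterministic and sufficiently H\"older continuous $\sigma$, then $Y$ is asymptotically equivalent to
\begin{equation}\label{eq:reiss}
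dZ_t=\sqrt{2\sigma(t)}\,dt+n^{-1/4}\,dB_t,\qquad t\in[0,1].
\end{equation}
This result gives the efficiency bound for the integrated volatility and leads to the spectral estimators. Bibinger and Rei\ss{} \cite{BR} extend the reduction to locally constant volatility to two dimensions, and allow a random volatility as long as the model stays conditionally Gaussian. These proofs compare covariance operators of Gaussian measures. They do not apply to \eqref{eq:model}, where the volatility and the signal are driven by the same Brownian motion.

Estimators are available for random volatilities, see \cite{JLMPV,HMS} and, for the function $\sigma$ in an ergodic version of \eqref{eq:model}, \cite{Sch}. Much less is known about the experiment itself. The likelihood expansions of Gloter and Jacod \cite{GJ} and Ogihara \cite{Ogi} are parametric and assume a nonrandom diffusion coefficient. The equivalence theorems for nonlinear diffusions in \cite{DH,DR,GL,Mar} concern the drift, with a known diffusion coefficient and no noise. We are not aware of any counterpart of \eqref{eq:reiss} for a volatility that depends on the hidden process.

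Our starting point is a device from another hidden model. Amorino and Pilipauskait\.e \cite{AP}, following Gloter \cite{Glo} and Samson and Thieullen \cite{ST}, estimate the parameters of a kinetic system from its positions only. They replace the hidden velocity by its local average. The increments of this surrogate are correlated and their variance is too small by a factor $2/3$. They correct for this factor, and they evaluate the coefficients at a \emph{lagged} surrogate, which is known before the noise of the increment is drawn.

\subsection{Our contribution}

We prove that \eqref{eq:model} is asymptotically equivalent to a Gaussian regression on $\sqrt{2\sigma}$ whose design is sampled from the path of $X$, as soon as $\sigma$ has H\"older regularity $\beta>1$ (Theorem \ref{th:eq}). The equivalence fails for $\beta\le1$ (Theorem \ref{th:noneq}), so the condition is exact.

The lagged surrogate is used twice. It first provides a preliminary estimator of $\sigma$. More importantly, we apply it to the \emph{exact score}, which is a conditional expectation of a nonlinear functional of the hidden path. Once the perturbation of $\sigma$ is evaluated at the surrogate, it is a function of the data and leaves the conditional expectation. Thanks to the lag, it is also independent of what remains, up to negligible terms. This identifies the information operator with an error that involves only one derivative of the perturbation (Lemma \ref{l:var}), which is what allows us to reach $\beta>1$.

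The proof borrows three other ideas. Adding exact values of the hidden process to recover a Markov structure comes from Gloter and Gobet \cite{GG}. Passing from local to global equivalence by splitting the sample comes from \cite{Nus}. The Gaussian approximation adapts to experiments the martingale embedding method of Eldan, Mikulincer and Zhai \cite{EMZ}.

Section \ref{s:model} contains the assumptions, Section \ref{s:main} the main results and Section \ref{s:ex} two examples. Section \ref{s:prep} states the intermediate results, from which the theorems are deduced in Section \ref{s:proof}. The intermediate results are proved in Appendix \ref{s:tech}.

\medskip
\noindent\textbf{Notation.} For two experiments $(P_\theta)$ and $(Q_\theta)$, the deficiency is the infimum over Markov kernels $\mathcal K$ of $\sup_\theta\|\mathcal KP_\theta-Q_\theta\|_{TV}$. Le Cam's distance $\Delta$ is the larger of the two deficiencies. We set $\dH^2(P,Q)=\int(\sqrt{dP}-\sqrt{dQ})^2$. This quantity is subadditive on products, decreases under kernels and is at most the Kullback--Leibler divergence. The affinity is $1-\dH^2/2$.

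Constants $C,c_0>0$ do not depend on $n$, on $(b,\sigma)$ or on running indices. A quantity is \emph{negligible} if it is $O(n^{-D})$ for every $D$. We write $U\prec u$, or $U=O_\prec(u)$, if $\P(|U|>n^\epsilon u)$ is negligible for every $\epsilon>0$, with the same uniformity. The notation is also used for deterministic $U$. Polynomially many such bounds hold simultaneously. We denote by $\|\cdot\|_r$ the $L^r$ norm and by $\|\cdot\|_{\psi_2}$ the sub-Gaussian norm.

\section{Model and assumptions}\label{s:model}

Fix $L>1$, $\alpha\in(0,1]$ and $\beta>0$. The parameter set $\Theta$ consists of all pairs $\theta=(b,\sigma)$ of functions on $\R$ satisfying the next two conditions.

\begin{assumption}\label{as1}
(Drift) The function $b$ is bounded by $L$ and is $\alpha$-H\"older with constant $L$.
\end{assumption}

\begin{assumption}\label{as2}
(Diffusion coefficient) We have $1/L\le\sigma\le L$. The derivatives of $\sigma$ up to order $\lceil\beta\rceil-1$ are bounded by $L$, and the one of that order is $(\beta-\lceil\beta\rceil+1)$-H\"older with constant $L$.
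\end{assumption}

Under these conditions \eqref{eq:model} has a unique weak solution, which is a Markov process. Given an integer $J=J_n\le n$, put $t_j=\lfloor jn/J\rfloor/n$ and $\tau_j=t_j-t_{j-1}$. We call $(t_{j-1},t_j]$ the $j$-th \emph{block} and $(X_{t_j})_{0\le j\le J}$ the \emph{skeleton}.

\begin{assumption}\label{as3}
(Number of blocks) With $\bar\beta=\min(\beta,2)$, we have $J=\lfloor n^\kappa\rfloor$ for some
$$\frac13<\kappa<\frac{\bar\beta}{2\bar\beta+1}.$$
\end{assumption}

Such a $\kappa$ exists exactly when $\beta>1$.

\section{Experiments and main results}\label{s:main}

Let $\cE_n$ be the experiment of observing $Y$, with parameter set $\Theta$. To define the regression experiment, let $U_j$ be uniform on the $j$-th block and $\zeta_j$ standard normal, all mutually independent and independent of $X$. The experiment $\cE_n^R$ consists in observing the \emph{design} $(X_{t_j},U_j,X_{U_j})_{j\le J}$ and the responses
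\begin{equation}\label{eq:reg}
R_j=\sqrt{2\sigma(X_{U_j})}+n^{-1/4}\tau_j^{-1/2}\,\zeta_j,\qquad j=1,\dots,J.
\end{equation}
By sufficiency, observing the responses is the same as observing \eqref{eq:reiss} with $\sigma(t)$ replaced by $\sigma(X_{U_j})$ on the $j$-th block.

\begin{theorem}[Equivalence]\label{th:eq}
Assume \ref{as1}--\ref{as3} with $\beta>1$. Then $\Delta(\cE_n,\cE_n^R)\to0$ as $n\to\infty$.
\end{theorem}

\begin{theorem}[Non-equivalence]\label{th:noneq}
Assume \ref{as1}--\ref{as2} with $\beta\le1$. Then $\liminf_n\Delta(\cE_n,\cE_n^R)>0$ for every choice of $J_n\to\infty$.
\end{theorem}

\begin{remark}
Given its design, \eqref{eq:reg} is an ordinary Gaussian regression with known variances. The points $X_{U_j}$ form a stratified sample from the occupation measure of $X$. A random design is natural here, since the data say nothing about $\sigma$ outside the range of the path. The design also carries all the information about $b$. Its size can be taken of order $n^{1/3+\epsilon}$, well below the effective sample size $\sqrt n$ of the responses.
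\end{remark}

\begin{remark}
Lipschitz volatilities are covered by the theorem of Rei\ss, while they are excluded here by Theorem \ref{th:noneq}. The reason is that the hidden state can be located only up to $n^{-1/4}$. A Lipschitz $\sigma$ can oscillate on this scale with the detectable amplitude $n^{-1/4}$. The regression sees such oscillations, but in the noisy data they are blurred.
\end{remark}

\begin{remark}
If the errors have a known standard deviation $\delta$, dividing the data by $\delta$ shows that Theorem \ref{th:eq} holds with $\delta^{1/2}n^{-1/4}$ in \eqref{eq:reg}. Our proof uses the Lamperti transform and the normality of the errors. It does not cover multidimensional diffusions, other error laws, or a volatility driven by a second hidden factor.
\end{remark}

\section{Motivating model examples}\label{s:ex}

\subsection{Local volatility}
A log-price with local volatility solves $dX_t=(r-\sigma^2(X_t)/2)\,dt+\sigma(X_t)\,dW_t$. A decreasing $\sigma$ produces the leverage effect, which conditionally Gaussian models exclude. These pairs $(b,\sigma)$ form a subset of a class $\Theta$, so Theorem \ref{th:eq} applies to them.

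\subsection{Particle tracking}
A molecule moving along a filament with diffusivity $D(x)$ corresponds to $\sigma=\sqrt{2D}$. By Theorem \ref{th:eq}, recovering the profile $D$ from one trajectory with localization errors amounts to a Gaussian regression on $(8D)^{1/4}$.

\section{Preparation for the proofs}\label{s:prep}

In this section and in the appendix we assume \ref{as1}--\ref{as3}. The classes are nested, so we may take $\beta\in(1,2]$. Put
$$\tau=1/J,\qquad M=\tau\sqrt n,\qquad K=n^{1/(4\beta+2)}.$$
Here $M$ is the effective sample size of a block and $1/K$ is the optimal bandwidth for estimating $\sigma$. Assumption \ref{as3} says that
\begin{equation}\label{eq:scales}
K/M\quad\text{and}\quad M^2\tau\quad\text{tend to zero polynomially in }n.
\end{equation}

\subsection{Pilot estimators and skeleton}

For $k\in\mathbb Z$ let $I_k=[k/K,(k+1)/K)$ and $I_k^*=[(k-1)/K,(k+2)/K)$. Let $\HH_k$ be the Sobolev space $H^1(I_k^*)$ with the norm
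$$|h|_k^2=K\int_{I_k^*}h^2+K^{-1}\int_{I_k^*}h'^2 .$$
Then $\|h\|_\infty\le C|h|_k$, and the normalized cosines form an orthonormal basis $(e_a)_{a\ge0}$ of $\HH_k$ with $\|e_a\|_\infty\le C/(1+a)$.

A \emph{pilot} is a data-dependent family of affine functions $(\hat\sigma_k)_k$, where $\hat\sigma_k$ has slope in $[-L,L]$ and takes a value in $[1/L,L]$ at the centre of $I_k$. We set
$$\rho_k=|\sigma-\hat\sigma_k|_k,\qquad q_k=\#\{j:\operatorname{dist}(X_{t_j},I_k)\le1/(4K)\}.$$

\begin{proposition}\label{p:pilot}
There is $\iota>0$ with the following property. Keep only the even blocks, or only the odd ones. From the $Y_i$ in these blocks, and also from the pairs $(X_{U_j},R_j)$ in these blocks, one can build a pilot such that
\begin{equation}\label{eq:acc}
\sum_{k:\,q_k>0}\big(q_k\rho_k^2+M\rho_k^2+M^2q_k\rho_k^4\big)\le n^{-\iota}
\end{equation}
with probability tending to one, uniformly on $\Theta$.
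\end{proposition}

Let $\cE_n^Y$ be the experiment of observing both $Y$ and the skeleton. The next result says that the skeleton can be simulated from $Y$.

\begin{proposition}\label{p:aug}
We have $\Delta(\cE_n,\cE_n^Y)\to0$.
\end{proposition}

Given the skeleton, the blocks are independent. Let $\Lambda(x)=\int_0^xdz/\sigma(z)$.

\begin{lemma}\label{l:bridge}
Keep the law of the skeleton, and let $\Lambda(X)$ be interpolated between the times $t_j$ by independent Brownian bridges. This changes the law of $X$ by $o(1)$ in total variation, uniformly on $\Theta$.
\end{lemma}

\subsection{Analysis of one block}\label{ss:block}

When we work on a single block, $\tau$ stands for its exact length, $m=n\tau$ and $M=\tau\sqrt n$. Rescale the block to $[0,1]$. For $s\in[1/(2L),2L]$ put $c=s\sqrt\tau$, so that $c^2m=s^2M^2$. The Gaussian reference model $P_0$ is the law of
$$y_i=cB_{i/m}+\varepsilon_i\quad(1\le i<m),\qquad B_t=(1-t)\int_0^t\frac{dW_r}{1-r}.$$
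Thus $B$ is a standard Brownian bridge. For a process $f$ on this probability space, set
$$S(f)=\E\Big[c\sum_if_{i/m}\,\varepsilon_i\,\Big|\,y\Big].$$
This is the score associated with a perturbation $f$ of the signal.

\begin{lemma}\label{l:gir}
Let $F:[0,1]\times\R\to\R$ have Lipschitz constant $[F]$ and satisfy $F(0,0)=F(1,0)=0$. Put $f_t=F(t,B_t)$ and let $P_F$ be the law of $(c(B+f)_{i/m}+\varepsilon_i)_i$. Then $\|S(f)\|_r\le C_r\sqrt M[F]$ for every $r\ge1$. If $\sqrt M[F]\le c_0$, then
$$\|dP_F/dP_0-1-S(f)\|_4\le CM[F]^2 .$$
\end{lemma}

Consider the bridge $X^0_t=tu+B_t$ from $0$ to $u$. As we shall see, changing its diffusion coefficient from $1$ to $1+g$ moves it, to first order, by
$$f^g_t=G(X^0_t)-tG(u),\qquad G(z)=\int_0^zg .$$
The following estimate is the one that rests on the lagged surrogate.

\begin{lemma}\label{l:var}
Let $|u|\le C\log n$, and let $g$ be bounded and absolutely continuous with $g'\in L^2(\R)$. Uniformly in $g$,
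$$\Big|\,\|S(f^g)\|_2-\Big(\frac{sM}2\,\E\int_0^1g(X_t^0)^2\,dt\Big)^{1/2}\Big|\prec\|g\|_\infty+\|g'\|_2 .$$
\end{lemma}

Now fix the end points $x\in I_k$ and $x'$ of a block, with $|x'-x|\le C\sqrt\tau\log n$, and fix a value of $\hat\sigma_k$. Under the modified law of Lemma \ref{l:bridge}, let $Q_\sigma^Y$ be the conditional law of the $Y_i$ strictly inside the block. Let $Q^R_\sigma$ be the conditional law of $(U_j,X_{U_j},R_j)$.

\begin{proposition}\label{p:block}
For $A\in\{Y,R\}$ there are a probability $Q_0^A$ and an $\HH_k$-valued statistic $\xi^A$, centred under $Q_0^A$, which do not depend on $\sigma$ and have the following properties.
\begin{itemize}
\item[(i)] Under $Q_0^A$ we have $\E|\xi^A|_k^r\prec M^{r/2}$ for every $r\ge2$.
\item[(ii)] If $M\rho_k^2\le n^{-\iota}$, then
$$\Big\|\sqrt{dQ^A_\sigma}-\big(1+\tfrac12\langle\xi^A,\sigma-\hat\sigma_k\rangle_k\big)\sqrt{dQ_0^A}\Big\|_2\prec\rho_k+M\rho_k^2+M\tau .$$
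\item[(iii)] Uniformly in $h\in\HH_k$, $\big|\,\|\langle\xi^Y,h\rangle_k\|_{L^2(Q_0^Y)}-\|\langle\xi^R,h\rangle_k\|_{L^2(Q_0^R)}\big|\prec|h|_k$.
\end{itemize}
\end{proposition}

\subsection{Gaussian approximation}

For a nonnegative operator $\Sigma$ of finite rank on a Hilbert space, let $N_h^\Sigma=\mathcal N(\Sigma h,\Sigma)$. This is the Gaussian shift experiment with information $\Sigma$. It is equivalent to observing $\sqrt\Sigma\,h$ in standard white noise.

\begin{lemma}\label{l:gauss}
The following hold with absolute constants.
\begin{itemize}
\item[(i)] For $j\le q$, let $\xi_j$ be a Hilbert-valued statistic with finitely many values, centred under a probability $Q_j$, with $|\xi_j|\le\mathsf b$. Put $\Sigma=\sum_j\E[\xi_j\otimes\xi_j]$ and $P_h=\bigotimes_j(1+\langle\xi_j,h\rangle)Q_j$. There are kernels $\mathcal K,\mathcal K'$ such that, whenever $\mathsf b|h|\le1/2$,
$$\dH^2(\mathcal KP_h,N_h^\Sigma)+\dH^2(P_h,\mathcal K'N_h^\Sigma)\le C\log^3(2q)\;\mathsf b^2|h|^2\big(1+\langle\Sigma h,h\rangle\big).$$
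\item[(ii)] If $\big|\,|\sqrt\Sigma h|-|\sqrt{\Sigma'}h|\,\big|\le a|h|$ for all $h$, then $\|\sqrt\Sigma-\sqrt{\Sigma'}\|\le Ca\log(2+\|\Sigma\|/a^2)$ in operator norm.
\end{itemize}
\end{lemma}

Part (ii) is a variant of Kato's estimate \cite{Kato} for the modulus of an operator.

\section{Proof of main results}\label{s:proof}

\subsection{Proof of Theorem \ref{th:eq}}
\begin{proof}
By Proposition \ref{p:aug} it suffices to compare $\cE_n^Y$ with $\cE_n^R$. We may use the modified law of Lemma \ref{l:bridge}. Given the skeleton, the observations $Y_{nt_j}$ are ancillary, and we drop them.

Let $\cE_n'$ be the experiment made of the skeleton, the odd blocks of $\cE_n^Y$ and the even blocks of $\cE_n^R$. We prove $\Delta(\cE_n^Y,\cE_n')\to0$. The proof of $\Delta(\cE_n',\cE_n^R)\to0$ is the same, with the parities exchanged and the second pilot of Proposition \ref{p:pilot}.

The two experiments share the skeleton and the odd blocks. We leave these unchanged, condition on them and compute the pilot from the odd blocks. With probability tending to one uniformly, \eqref{eq:acc} holds and all increments of the skeleton are at most $\sqrt\tau\log n$. The even blocks are conditionally independent. We sort them into groups according to the cell $I_k$ that contains their starting point. Group $k$ has at most $q_k$ blocks. Fix $k$ and put $h=\sigma-\hat\sigma_k$.

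Let $0<\epsilon<\iota/2$ and $\mathsf b=n^\epsilon\sqrt M$, so that $\mathsf b\rho_k\le1/2$ for large $n$. For each block $j$ of the group and each $A\in\{Y,R\}$, set $\xi_j^A$ to zero when its norm exceeds $\mathsf b/2$, take its conditional expectation on a fine finite partition, and centre it. By Proposition \ref{p:block}(i), this changes $\xi_j^A$ by at most $1/n$ in $L^2$. Hence (ii) and (iii) of that proposition remain true, and $\xi_j^A$ now has finitely many values, of norm at most $\mathsf b$. Let $\Sigma^A=\sum_j\E[\xi_j^A\otimes\xi_j^A]$. We make three approximations.

First, $\sqrt{1+z}=1+z/2+O(z^2)$. By Proposition \ref{p:block}(ii), the squared Hellinger distance between the law of the group and $\bigotimes_j(1+\langle\xi_j^A,h\rangle_k)Q_{0,j}^A$ is therefore at most
$$n^{C\epsilon}q_k(\rho_k^2+M^2\rho_k^4+M^2\tau^2).$$

Second, $\langle\Sigma^Ah,h\rangle_k\le q_k\mathsf b^2\rho_k^2$. By Lemma \ref{l:gauss}(i), we can pass from this product to $N_h^{\Sigma^A}$, and back, with squared error at most $n^{C\epsilon}M\rho_k^2(1+Mq_k\rho_k^2)$.

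Third, by Proposition \ref{p:block}(iii) and the triangle inequality in $\ell^2$, Lemma \ref{l:gauss}(ii) applies to $\Sigma^Y$ and $\Sigma^R$ with $a=n^\epsilon\sqrt{q_k}$. The white noise versions of the two Gaussian shifts are thus at squared distance at most $n^{C\epsilon}q_k\rho_k^2$.

Composing the kernels, we can transform the group from either type into the other. The kernels depend only on the skeleton and the pilot, and every choice in their construction can be made measurably. Summing over the independent groups and using $\sum_kq_k\le CJ$, we bound the total squared Hellinger error by $n^{C\epsilon}(n^{-\iota}+M^2\tau)$. By \eqref{eq:scales}, this tends to zero if $\epsilon$ is small.
\end{proof}

\subsection{Proof of Theorem \ref{th:noneq}}
\begin{proof}
Take $b=0$ and the two coefficients
$$\sigma_0=1,\qquad\sigma_1(x)=\frac1{1+\lambda\cos(\omega_0n^{1/4}x)},\qquad\lambda=an^{-1/4}.$$
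We shall fix a large constant $A$, then a large $\omega_0$, and finally $a>0$ with $2a\omega_0\le1$. Both parameters then lie in $\Theta$ for large $n$. If $\Delta(\cE_n,\cE_n^R)$ tended to zero along a subsequence, so would the difference between the affinities of this pair in the two experiments. We show that it does not.

\emph{The regression.} Under $\sigma_0$,
$$\E\Big|\sum_j\tau_je^{2i\omega_0n^{1/4}X_{U_j}}\Big|^2\le\sum_j\tau_j^2+\int_0^1\!\!\int_0^1e^{-2\omega_0^2\sqrt n|t-t'|}\,dt\,dt'\to0 .$$
Hence $V=\sqrt n\sum_j\tau_j(\sqrt{2\sigma_1(X_{U_j})}-\sqrt2)^2$ tends to $a^2/4$ in probability. Given the design, the affinity of the responses is $e^{-V/8}$. By the Cauchy--Schwarz inequality, a set of designs of vanishing probability under $\sigma_0$ contributes $o(1)$. So the affinity in $\cE_n^R$ is at most $e^{-a^2/32}+o(1)$.

\emph{The noisy data.} Add to $Y$ the skeleton with $\lfloor\sqrt n/A\rfloor$ blocks. This can only decrease the affinity. Rescale one of these blocks to $[0,1]$ by Brownian scaling. Let $c^2$ be its original length and $m=nc^2$, so that $A_n:=c\sqrt m\to A$. The rescaled process $X$ starts at $0$ and has coefficient $1/(1+\lambda\cos(\omega x+\phi))$, where $\omega=\omega_0\sqrt{A_n}$ and $\phi$ depends on the starting point. The data of the block are $(cX+\varepsilon,X_1)$, where $cX+\varepsilon$ stands for $(cX_{i/m}+\varepsilon_i)_{i<m}$.

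Write $X=\Phi(Z)$, where $Z$ is the Lamperti transform of $X$. Then $|\Phi(z)-z|\le2\lambda/\omega$. The process $Z$ has unit diffusion coefficient and drift $-\frac12\lambda\omega\sin(\omega Z+\phi)+O(\lambda^2)$, where $O(\lambda^2)$ may depend on $A$ and $\omega_0$. Choose $\omega_0$ so large that $\omega\ge A_n$ and $\omega^2e^{-\omega^2/(10A_n)}\le1$. We move to the law under $\sigma_0$ in three steps.

(a) Replacing $cX+\varepsilon$ by $cZ+\varepsilon$ shifts the Gaussian noise by a vector of norm at most $2A_n\lambda/\omega$. This costs at most $2\lambda$ in Hellinger distance.

(b) We remove the drift of $Z$. The Girsanov density is $1-\lambda N/2+O(\lambda^2)$ in $L^2$, where by It\^o's formula
$$N=\omega\int_0^1\sin(\omega Z_t+\phi)\,dZ_t=\cos\phi-\cos(\omega Z_1+\phi)-\frac{\omega^2}2\int_0^1\cos(\omega Z_t+\phi)\,dt .$$
Without drift, $Z_t$ is conditionally Gaussian given the data, with variance
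$$v(t)=\sup\Big\{f(t)^2:\ f\in H_0^1(0,1),\ \int f'^2+c^2\sum_if(i/m)^2\le1\Big\}.$$
A tent function centred at $t$ with half-width $r=\min(t,1-t,1/A_n)$ gives $v(t)\ge r/5$. Consequently
$$\big|\E[N\mid\text{data}]\big|\le2+\frac{\omega^2}2\int_0^1e^{-\omega^2v(t)/2}\,dt\le13,$$
and this step costs at most $7\lambda$ for large $n$.

(c) It remains to compare $(cZ+\varepsilon,\Phi(Z_1))$ with $(cZ+\varepsilon,Z_1)$, where $Z_t=tZ_1+B_t$ is a Brownian motion. As in (a), we replace $tZ_1$ by $t\Phi(Z_1)$ in the noisy part of the first pair at cost $2\lambda$. The two laws are then images under the same kernel of the laws of $\Phi(Z_1)$ and $Z_1$. Their density ratio at $z$ is $\exp(O(\lambda(1+|z|)))$ with an absolute constant, so their distance is at most $C\lambda$.

Thus, for large $n$ and every starting point, the two block laws are within $C_0\lambda$ of each other, where $C_0$ is an absolute constant. By the Markov property, the affinity in $\cE_n$ is at least
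$$(1-C_0^2\lambda^2/2)^{\sqrt n/A}\to e^{-C_0^2a^2/(2A)} .$$
This exceeds $e^{-a^2/32}$ when $A>16C_0^2$.
\end{proof}

\appendix
\section{Proof of technical results}\label{s:tech}

We shall use the following fact twice. Let $\Lap\ge0$ be the Dirichlet or Neumann Laplacian on an interval of integers, and let $s\in[1/(2L),2L]$. Then
\begin{equation}\label{eq:decay}
0\le\big(I+ns^{-2}\Lap\big)^{-1}_{ii'}\le Ce^{-c_0|i-i'|/\sqrt n}.
\end{equation}
Indeed, this is the transition matrix of a killed or reflected random walk, with jump rate $n/s^2$ in each direction, at an independent standard exponential time. The displacement of the free walk at that time, divided by $\sqrt n$, has a bounded exponential moment. In the Neumann case the matrix is stochastic.

\subsection{Proof of Proposition \ref{p:pilot}}
\begin{proof}
\emph{Step 1: a regression with lagged design.} We extract from each retained block $j$ the same number $p$ of pairs $(x_i,z_i)$, numbered in chronological order, such that
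\begin{equation}\label{eq:pairs}
z_i=f(x_i)+e_i+O_\prec(K^{-\beta}),\qquad x_i-X_{t_j}\prec\sqrt\tau .
\end{equation}
Moreover, for some filtration $(\mathcal A_i)$, the variable $x_i$ is $\mathcal A_i$-measurable, $e_i$ is $\mathcal A_{i+2}$-measurable, $\E[e_i|\mathcal A_i]=0$, and $\E[|e_i|^r|\mathcal A_i]\le C_r(p/M)^{r/2}$ for all $r$.

For the regression data, take $p=1$, $f=\sqrt{2\sigma}$ and the pairs $(X_{U_j},R_j)$. For the noisy data, take $p=\lfloor M/2\rfloor$ and $f=\sigma^2$. Cut the beginning of the block into $p+2$ groups of $d=\lfloor\sqrt n\rfloor$ observations, with averages $\tilde X_1,\dots,\tilde X_{p+2}$. Following \cite{AP}, put
$$x_l=\tilde X_l,\qquad z_l=\frac32\cdot\frac nd\Big((\tilde X_{l+2}-\tilde X_{l+1})^2-\frac2d\Big).$$
The difference $\tilde X_{l+2}-\tilde X_{l+1}$ is the sum of an error of variance $2/d$ and of $\int w\,dX$. The weight $w$ is supported after the last time of group $l$, and $\int w^2=(d/n)(2/3+1/(3d^2))$. Dropping the drift and freezing $\sigma(X)$ at that time changes $z_l$ by $O_\prec(n^{-1/4})$. After this change, $z_l$ is an affine function of the square of a conditionally Gaussian variable, and we let $e_l$ be its centred version. The surrogate $x_l$ is within $O_\prec(n^{-1/4})$ of the frozen state, and $n^{-1/4}\le K^{-\beta}$. This gives \eqref{eq:pairs}.

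\emph{Step 2: local linear fits.} Merge consecutive blocks into \emph{slots} with lengths between $\ell$ and $3\ell$, where $\ell=K^{-2}\log^{-4}n$. By \eqref{eq:scales}, $\tau/\ell$ is polynomially small. Outside an event of negligible probability, the path and the design points of each slot stay in an interval of length $1/(4K)$, and $\sup|X|\le\log n$.

Say that a slot is \emph{used for} $k$ if its first design point lies in $I_k^*$. This choice is predictable. Let $o_k$ be the total length of these slots and $N_k\asymp pJo_k$ the number of their pairs. Every time at which $X$ is within $1/(2K)$ of $I_k$ belongs to a used slot. Therefore
\begin{equation}\label{eq:count}
q_k\le CJo_k,\qquad\sum_ko_k\le3,\qquad\#\{k:q_k>0\}\le CK\log n .
\end{equation}

On the used slots, regress $z_i$ by least squares on $(1,v_i)$. Here $v_i$ is $Kx_i-k-\frac12$, truncated to $[-2,2]$. The truncation is inactive on the good event.

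In a slot $[t,t+\ell']$ we have $X_{t+r}-X_t=\sigma(X_t)(W_{t+r}-W_t)+O_\prec(\ell)$. The empirical variance of its design points is thus
$$\sigma^2(X_t)\,\ell'V+O_\prec(\ell^{3/2}+\sqrt{\tau\ell}),$$
where $V$ has the law of $\int_0^1(W_r-\int_0^1W)^2dr$. This is an infinite weighted sum of independent $\chi^2$ variables, so $1/V$ has all moments. Hence the Gram matrix of the regression, divided by $N_k$, has an inverse of norm $O_\prec(1)$.

Next apply Burkholder's inequality, separately for even and odd $i$, to the sum of $(1,v_i)e_i$ over the first $N$ used pairs. A union bound over $N$ and $k$ shows that the full sum is $O_\prec((N_kp/M)^{1/2})$. By Taylor's formula, the fit therefore estimates $f$ and $f'/K$ at the centre of $I_k$ with squared error $O_\prec(p/(MN_k)+K^{-2\beta})$. We clip these estimates to their possible ranges, convert them into estimates of $\sigma$ and $\sigma'$ by the chain rule, and clip the slope to $[-L,L]$. This defines $\hat\sigma_k$. Since $K^{-2\beta}=K/\sqrt n$, we obtain
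\begin{equation}\label{eq:rho}
\rho_k^2\prec n^{-1/2}(o_k^{-1}+K)\qquad\text{whenever }q_k>0 .
\end{equation}

\emph{Step 3: rarely visited cells.} We show that, with probability tending to one uniformly,
\begin{equation}\label{eq:occ}
\sum_{k:\,q_k>0}o_k^{-1}\le K^2\log^3n .
\end{equation}
Let $T_k$ be the first time at which $X$ is within $1/(4K)$ of $I_k$. Let $O_k$ be the time that $Z=\Lambda(X)$ spends within $\varrho=1/(4LK)$ of $Z_{T_k}$ during $[T_k,1]$. On the good event, $o_k\ge O_k\vee n^{-1}$ whenever $q_k>0$, so it suffices to bound the sum of the $(O_k\vee n^{-1})^{-1}$.

The drift of $Z$ is bounded, so its law has a density bounded in $L^2$ with respect to the Wiener measure. We may thus take $Z$ to be a Brownian motion. Put $\eta=1/\log n$. With probability tending to one, $Z$ attains both its extrema before time $1-\eta$. In that case $T_k\le1-\eta$ whenever $q_k>0$.

Let $\psi(0)=\psi'(0)=0$ and $\psi''=\varrho^{-1}1_{[-\varrho,\varrho]}$. Since $\psi\ge0$, It\^o's formula gives
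$$\frac{O_k}{2\varrho}\ge\sup_{T_k\le t\le1}\Big(-\int_{T_k}^t\psi'(Z_r-Z_{T_k})\,dZ_r\Big).$$
The martingale on the right has quadratic variation at least $1-T_k-O_k$. By a time change and the reflection principle,
$$\P(O_k\le r,\ T_k\le1-\eta)\le CrK/\sqrt\eta\qquad\text{for }r\le\eta/2 .$$
Integrating, $\E[(O_k\vee n^{-1})^{-1};\,T_k\le1-\eta]\le CK\log^{3/2}n$. Summation over $|k|\le CK\log n$ and Markov's inequality give \eqref{eq:occ}.

Finally, by \eqref{eq:count}, \eqref{eq:rho} and \eqref{eq:occ}, the left side of \eqref{eq:acc} is at most $n^\epsilon(K/M+\tau K^2)$ with probability tending to one, for every $\epsilon>0$. We conclude by \eqref{eq:scales}.
\end{proof}

\subsection{Proof of Proposition \ref{p:aug}}
\begin{proof}
We must simulate the skeleton from $Y$. For $1\le j\le J$, consider the window $[t_j-w,t_j+w]\cap[0,1]$, where $w=\lceil\sqrt n\log^2n\rceil/n$. These windows are disjoint. Let $\mathcal H$ be generated by $Y$ and by the values of $X$ at all their end points other than $t=1$. Given $\mathcal H$, the $X_{t_j}$ are independent.

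Fix a window and give the index $0$ to the time $t_j$. Let $Q_s=I+ns^{-2}\Lap$, with the Neumann Laplacian on the grid points of the window. Put $\mu_j(s)=(Q_s^{-1}Y)_0$ and $v_j(s)=(Q_s^{-1})_{00}$.

\emph{Step 1: the Gaussian smoother.} We have $v_j(s)=\sup_ff_0^2/\langle Q_sf,f\rangle$. Take $f=1$ for a lower bound, and use $f_0^2\le C(n^{-1/2}|f|^2+n^{1/2}\langle\Lap f,f\rangle)$ for an upper bound. This gives
$$c_0n^{-1/2}\log^{-2}n\le v_j(s)\le Cn^{-1/2}.$$
Also $\partial_sQ_s^{-1}=(2/s)(Q_s^{-1}-Q_s^{-2})$, so that $|\partial_sv_j|\le Cv_j$.

The matrices $Q_s^{-1}$ and $Q_s^{-2}$ are stochastic. Hence the contribution of the signal to $\mu_j-X_{t_j}$ and to $\partial_s\mu_j$ is at most a constant times the oscillation of $X$ on the window. The contribution of the errors is Gaussian with variance at most $Cv_j$. Both quantities are thus $O_\prec(n^{-1/4})$, and a polynomially fine grid makes this uniform in $s$. It follows that, uniformly in $s$ and $s'$,
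\begin{equation}\label{eq:lip}
\dH\big(\mathcal N(\mu_j(s),v_j(s)),\,\mathcal N(\mu_j(s'),v_j(s'))\big)\prec|s-s'| .
\end{equation}

\emph{Step 2: the true conditional law.} Let $x$ be the value of $X$ at the left end of the window. Put $s_j=\sigma(x)$ and $\hat X_t=x+s_j(\Lambda(X_t)-\Lambda(x))$. Then $\hat X$ is a Brownian motion with variance $s_j^2$ and a bounded drift, and $|\hat X_t-X_t|\le C|X_t-x|^2$.

Compare the law of $(\hat X,Y)$ on the window, given $x$, with the Gaussian model in which $\hat X$ has no drift and $Y_i=\hat X_{i/n}+\varepsilon_i$. The Kullback--Leibler divergence is at most $C(w+nw^3)\prec n^{-1/2}$. By the chain rule, the same bound holds in expectation for the conditional laws of $\hat X_{t_j}$ given $\mathcal H$.

In the Gaussian model, that conditional law is obtained from $\mathcal N(Q_{s_j}^{-1}Y,Q_{s_j}^{-1})$ by conditioning on one or two end coordinates. By \eqref{eq:decay}, their covariances with coordinate $0$ are negligible, while the inverse of their covariance matrix has norm at most $\|Q_{s_j}\|\le Cn$. So the conditional law is at negligible distance from $\mathcal N(\mu_j(s_j),v_j(s_j))$, outside an event of negligible probability.

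Finally we return from $\hat X_{t_j}$ to $X_{t_j}$. On the set where $|z-\mu_j|\le\sqrt{v_j}\log n$, this change of variable has displacement $O_\prec(n^{-1/2})$ and derivative $1+O_\prec(n^{-1/4})$. It therefore multiplies the Gaussian density by $1+O_\prec(n^{-1/4})$. The complement of this set has negligible mass under both laws.

\emph{Step 3: the kernel.} Let $\tilde x_j$ be the average of the last $\lfloor\sqrt n\rfloor$ observations before $t_j$. If $\tilde x_j\in I_k$, put $\hat s_j=\hat\sigma_k(\tilde x_j)$, using the pilot built from $Y$. Then $|\hat s_j-s_j|\le C\rho_k+O_\prec(n^{-1/4})$, and $j$ is counted in $q_k$.

Draw the skeleton from $\bigotimes_j\mathcal N(\mu_j(\hat s_j),v_j(\hat s_j))$, which depends on $Y$ only. By Step 2, \eqref{eq:lip} and \eqref{eq:acc}, its squared Hellinger distance to the true conditional law given $\mathcal H$ is at most $n^\epsilon(n^{-\iota}+J/\sqrt n)$ with probability tending to one, for every $\epsilon>0$. Hence the joint laws of $Y$ and the skeleton are at total variation distance $o(1)$, uniformly on $\Theta$.
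\end{proof}

\subsection{Proof of Lemma \ref{l:bridge}}
\begin{proof}
The process $\Lambda(X)$ has unit diffusion coefficient and drift $(b/\sigma-\sigma'/2)(X)$. This drift is H\"older of order $\alpha'=\min(\alpha,\beta-1)$. Freezing it at the start of each block costs at most $CJ\tau^{1+\alpha'}=C\tau^{\alpha'}$ in Kullback--Leibler divergence. The bridges of the frozen process are Brownian bridges, and the claim follows from the chain rule.
\end{proof}

\subsection{Proof of Lemma \ref{l:gir}}

For an absolutely continuous $H$ with $H_0=0$, put $DH_t=H'_t+H_t/(1-t)$. Adding $\int_0^\cdot DH$ to $W$ adds $H$ to $B$. Call a process \emph{adapted} if its value at time $t$ depends only on $W$ up to $t$ and on the $\varepsilon_i$ with $i/m<t$. For adapted $H$ with $\E\int(DH)^2<\infty$,
\begin{equation}\label{eq:ibp}
S(H)=\E\Big[\int_0^1DH_t\,dW_t\,\Big|\,y\Big].
\end{equation}
To see this, multiply both sides by a smooth test function $\varphi(y)$ and integrate by parts, in $\varepsilon_i$ on the left and in $W$ on the right. Both expectations equal $\E\sum_icH_{i/m}\partial_i\varphi(y)$.

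\begin{proof}[Proof of the lemma]
We put the low frequencies of $f$ into a drift and the high frequencies into the errors. Let $\eta=\sqrt M[F]$ and extend $f$ by zero to negative times. Define
$$H_t=\min\big(1,M(1-t)\big)\,M\int_{t-1/M}^tf_r\,dr .$$
From $f_0=f_1=0$ and $\|f_t-f_r\|_{\psi_2}\le C[F]|t-r|^{1/2}$ we get, for every $t$,
$$\|H_t\|_{\psi_2}\le C[F],\qquad\|DH_t\|_{\psi_2}\le C\eta,\qquad\|f_t-H_t\|_{\psi_2}\le C\eta/M .$$
Let $d_i^0=c(f-H)_{i/m}$ and $N^0=\int DH\,dW+\langle d^0,\varepsilon\rangle$. Since $c^2m\le CM^2$, we have $\|N^0\|_r\le C_r\eta$. By \eqref{eq:ibp}, $S(f)=\E[N^0|y]$, which proves the first claim.

Now put $B^*=B-H$ and $d_i=c(F(\cdot,B^*)-H)_{i/m}$. Then $\|\,|d-d^0|\,\|_{\psi_2}\le C\eta^2$. Let
$$N=\int DH\,dW+\langle d,\varepsilon\rangle,\qquad V=\int(DH)^2+|d|^2,\qquad\mathcal R=e^{N-V/2}.$$
We have $\|\sqrt V\|_{\psi_2}\le C\eta$. For $\eta\le c_0$, it follows that $\E\mathcal R=1$ and $\E\mathcal R^8\le(\E e^{120V})^{1/2}\le C$.

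Under the measure with density $\mathcal R$, the process $B^*$ is a Brownian bridge and $\varepsilon-d$ is an independent standard normal vector. Since $y=c(B^*+F(\cdot,B^*))+(\varepsilon-d)$, we get $dP_F/dP_0=\E[\mathcal R|y]$. The inequality $|e^z-1-z|\le z^2(1+e^z)$ gives $\|\mathcal R-1-N^0\|_4\le C\eta^2$, and conditioning on $y$ completes the proof.
\end{proof}

\subsection{Proof of Lemma \ref{l:var}}
\begin{proof}
By homogeneity, let $\|g\|_\infty+\|g'\|_2=1$. For an adapted process $e$ write
$$B[e]_t=(1-t)\int_0^t\frac{e_r\,dW_r}{1-r}.$$
We shall use that the expected occupation density of $X^0$ is bounded, because $\int_0^1(t(1-t))^{-1/2}dt<\infty$.

\emph{Step 1: two reductions.} We first show that
\begin{equation}\label{eq:crude}
\|S(B[e])\|_2^2\le CM\,\E\int_0^1e_t^2\,dt .
\end{equation}
Let $dv_t=-(M+(1-t)^{-1})v_t\,dt+e_t\,dW_t$ with $v_0=0$. Then $\E v_t^2\le\int_0^te^{-2M(t-r)}\E e_r^2\,dr$ and $D(B[e]-v)=Mv$. By \eqref{eq:ibp}, the left side of \eqref{eq:crude} is at most $2M^2\E\int v^2+2c^2\sum_i\E v_{i/m}^2$, and the claim follows.

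By It\^o's formula, $f^g=B[g(X^0)]+H$, where
$$DH_t=\frac12g'(X_t^0)+\frac{G(X_t^0)-G(u)-g(X_t^0)(X_t^0-u)}{1-t}.$$
The numerator is at most $|X^0_t-u|^{3/2}$ in absolute value. Hence $\E\int(DH)^2\le C(1+|u|^3)$, and \eqref{eq:ibp} gives $\|S(H)\|_2\prec1$.

\emph{Step 2: the lagged surrogate.} Divide $(0,1]$ at grid points into consecutive intervals $A_1,A_2,\dots$ with lengths between $w$ and $3w$, where $w=M^{-1}\log^2n$. Let $\tilde X_l$ be the average of $y_i/c+ui/m$ over $A_l$. Put
$$\gamma_l=g(\tilde X_{l-4})\quad(l>4),\qquad\gamma_l=0\quad(l\le4),$$
and let $\gamma$ be the adapted process equal to $\gamma_l$ on $A_l$.

For $l>4$ and $t$ within $Cw$ of $A_l$, we have $\tilde X_{l-4}-X_t^0\prec\sqrt w$. If $|z'-z|\le\varrho$, then $|g(z')-g(z)|^2\le\varrho\int_{z-\varrho}^{z+\varrho}g'^2$. We apply this with $z=X^0_t$ and $\varrho=n^\epsilon\sqrt w$, and integrate in $t$ using the occupation bound. The result is
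\begin{equation}\label{eq:freeze}
\E\int_0^1(\gamma_t-g(X_t^0))^2\,dt\prec\frac1M,\qquad\sum_l\E(\gamma_{l+1}-\gamma_l)^2\prec1 .
\end{equation}
By Step 1, $\|S(f^g)-S(B[\gamma])\|_2\prec1$. Since the $\gamma_l$ are functions of $y$,
$$S(B[\gamma])=\sum_l\gamma_l\,\chi_l,\qquad\chi_l=S(B[1_{A_l}]).$$

\emph{Step 3: the $\chi_l$ are local.} Write $y=\Gamma\dot W+\varepsilon$, with a linear map $\Gamma:L^2(0,1)\to\R^{m-1}$. Then $\E[\varepsilon|y]=(I+\Gamma\Gamma^*)^{-1}y$, and the conditional mean of $\dot W$ is the function $\vartheta=\Gamma^*\E[\varepsilon|y]$. The covariance kernel of $\vartheta$ is that of the operator $\Pi=\Gamma^*(I+\Gamma\Gamma^*)^{-1}\Gamma$. Taking the conditional expectation of a Gaussian bilinear form gives
$$\chi_l=\int_{A_l}(\vartheta_t^2-\E\vartheta_t^2)\,dt,\qquad c_{ll'}:=\E[\chi_l\chi_{l'}]=2\int_{A_l}\int_{A_{l'}}\Pi(t,t')^2\,dt\,dt' .$$

The function $\vartheta$ is $D$ applied to the linear interpolation of $\E[B|y]$. On the grid, with the Dirichlet Laplacian,
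$$\E[B|y]=B-(m\Lap+c^2I)^{-1}(m\Lap B-c\varepsilon).$$
Both $D$ and second differences annihilate the function $1-t$. Therefore, on a grid cell, $D$ applied to the interpolation of $B$ depends only on the increments of $W$ in that cell. Likewise $(\Lap B)_i$ depends only on the increments in the two adjacent cells.

We have $m/c^2=n/s^2$, and each $A_l$ contains at least $\sqrt n\log^2n$ grid cells. By \eqref{eq:decay}, up to a term that is negligible in $L^2$, the variable $\chi_l$ is thus a centred function of the increments of $W$ and of the errors in $A_{l-1}\cup A_l\cup A_{l+1}$.

We now use the lag. Let $l\le l'$, and replace the $\chi$'s by these local versions. If $l'\le l+2$, then $\gamma_l\gamma_{l'}$ is independent of $\chi_l\chi_{l'}$. If $l'\ge l+3$, then $\chi_{l'}$ is independent of $(\gamma_l,\gamma_{l'},\chi_l)$, and in particular $c_{ll'}$ is negligible. Up to a negligible term we obtain
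\begin{equation}\label{eq:quad}
\|S(B[\gamma])\|_2^2=\sum_{l,l'}\E[\gamma_l\gamma_{l'}]\,c_{ll'}=2\int_0^1\E[\gamma_t^2]\,k(t)\,dt-\frac12\sum_{l,l'}\E(\gamma_l-\gamma_{l'})^2c_{ll'},
\end{equation}
where $k(t)=\int_0^1\Pi(t,t')^2dt'$.

\emph{Step 4: the constant.} The map $D$ is an isometry from $H_0^1(0,1)$ onto $L^2(0,1)$, and $\Gamma D\psi=(c\psi(i/m))_i$. For $1\le p<m$, let $\psi_p$ be the linear interpolation of $\sin(\pi pt)$ on the grid. The nonzero eigenvalues of $\Pi$ and their eigenfunctions are
$$a_p=\Big(1+\frac{4n}{s^2}\sin^2\frac{\pi p}{2m}\Big)^{-1},\qquad\frac{D\psi_p(t)}{\|\psi_p'\|_2}=\sqrt2\cos(\pi p\bar t)+O\Big(1\wedge\frac1{p(1-t)}\Big),$$
where $\bar t$ is the midpoint of the grid cell containing $t$. The sequence $a_p$ is decreasing, and comparison with an integral gives
$$\sum_pa_p^2=\frac{sM}\pi\int_0^\infty\frac{dv}{(1+v^2)^2}+O(1)=\frac{sM}4+O(1).$$
Thus $k\le CM$. Abel summation of $\sum_pa_p^2\cos(2\pi p\bar t)$ also gives $|k(t)-sM/4|\le C\log n/(t(1-t))$. Together these bounds imply $\int_0^1|k-sM/4|\le C\log^2n$.

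Finally $0\le c_{ll'}\le2\int_{A_l}k\prec1$, so the last sum in \eqref{eq:quad} is $O_\prec(1)$ by \eqref{eq:freeze}. Therefore
$$\|S(B[\gamma])\|_2^2=\frac{sM}2\,\E\int_0^1\gamma_t^2\,dt+O_\prec(1).$$
Taking square roots and using the first bound in \eqref{eq:freeze} once more proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{p:block}}
\begin{proof}
Let $s=\hat\sigma_k(x)$, $c=s\sqrt\tau$ and $u=(x'-x)/c$. Let $\mathsf p$ be the projection of $\R$ onto $[-\log^2n,\log^2n]$. For $h\in\HH_k$ define $Th(z)=h(x+c\,\mathsf p(z))/s$. By \eqref{eq:scales} this is well defined, and
\begin{equation}\label{eq:T}
\|Th\|_\infty\le C|h|_k,\qquad\|(Th)'\|_2^2\le CK\sqrt\tau\,|h|_k^2\le C|h|^2_k .
\end{equation}
Put $g=T\sigma-1$ and $\hat g=T\hat\sigma_k-1$. Both have Lipschitz constant at most $C\sqrt\tau$. Moreover $\|\hat g\|_\infty\prec\sqrt\tau$ and $\|g\|_\infty\prec\delta:=\rho_k+\sqrt\tau$.

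Let $\Lambda_g(z)=\int_0^z(1+g)^{-1}$. Outside an event of negligible probability, the rescaled bridge $(X-x)/c$ stays in $[-\log^2n,\log^2n]$ and coincides with
$$X^g_t=\Lambda_g^{-1}\big(t\Lambda_g(u)+B_t\big).$$
We may therefore compute $Q_\sigma^A$ from $X^g$. We define $Q_0^A$ in the same way, with $\hat g$ in place of $g$.

\emph{The noisy block.} After subtracting the linear interpolation of $x$ and $x'$, the data have law $P_{F^g}$, where $F^g(t,z)=\Lambda_g^{-1}(t\Lambda_g(u)+z)-tu-z$. We have $|F^g|\le C\|g\|_\infty(|z|+|u|)$ and
$$\partial_zF^g=g(tu+z+F^g),\qquad\partial_tF^g=u\,g(tu+z+F^g)-G(u)+O(|u|\,\|g\|_\infty^2).$$
Removing $F^g$ from the argument of $g$ makes an error $O_\prec(\delta^2)$ when $|z|\le3\log^2n$, and no error otherwise. So $[F^g]\prec\delta$, and $F^g$ differs from $G(tu+z)-tG(u)$ by a function with Lipschitz constant $O_\prec(\delta^2)$.

Let $\mathcal L_g=dP_{F^g}/dP_0$. Lemma \ref{l:gir} and the inequality $|\sqrt{1+z}-1-z/2|\le z^2/2$ give
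\begin{equation}\label{eq:sqrt}
\big\|\sqrt{\mathcal L_g}-1-\tfrac12S(f^g)\big\|_2\prec M\delta^2 .
\end{equation}
The same holds for $\hat g$, and $\|\mathcal L_{\hat g}-1\|_4\prec\sqrt{M\tau}$.

Let $\xi^Y$ be $\sum_aS(f^{Te_a})\,e_a$, centred under $Q_0^Y$. By Lemma \ref{l:gir}, $\|S(f^{Th})\|_r\prec\sqrt M\|h\|_\infty$ under $P_0$, and therefore also under $Q_0^Y$. Since $\sum_a\|e_a\|_\infty^2\le C$, Minkowski's inequality gives (i).

The variable $\langle\xi^Y,h\rangle_k$ is $S(f^{Th})$ minus its mean under $Q^Y_0$. This mean is $\E[(\mathcal L_{\hat g}-1)S(f^{Th})]\prec M\sqrt\tau\,|h|_k$. As $f^g$ is linear in $g$ and $g-\hat g=T(\sigma-\hat\sigma_k)$, property (ii) follows from \eqref{eq:sqrt} for $g$ and $\hat g$, by H\"older's inequality.

Changing the measure from $Q_0^Y$ to $P_0$ changes the $L^2$ norm of $S(f^{Th})$ by at most $\|S(f^{Th})\|_4\|\mathcal L_{\hat g}-1\|_4\prec M\sqrt\tau\,|h|_k$. Since $M\sqrt\tau\le1$, Lemma \ref{l:var} and \eqref{eq:T} yield, for $A=Y$,
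\begin{equation}\label{eq:common}
\|\langle\xi^A,h\rangle_k\|_{L^2(Q_0^A)}=\Big(\frac{sM}2\,\E\int_0^1Th(X_t^0)^2\,dt\Big)^{1/2}+O_\prec(|h|_k).
\end{equation}

\emph{The regression block.} In rescaled form the data are $U$, $X^g_U$ and $R$. The time $U$ is uniform on $[0,1]$, and $R$ is conditionally normal with mean $(2s(1+g(X_U^g)))^{1/2}$ and variance $1/M$.

Put $v=t(1-t)$ and $a_g(z)=\Lambda_g(z)-t\Lambda_g(u)$. The density of $X_t^g$ is
$$p_g(z)=\frac{\exp(-a_g(z)^2/(2v))}{\sqrt{2\pi v}\,(1+g(z))}.$$
With $a$ equal to either $a_g$ or $a_{\hat g}$, we have
$$|a_g-a_{\hat g}|\le C\rho_k\big((1-t)|z|+t|z-u|\big)\le C\rho_k(|a|+v|u|).$$
Hence $|\log(p_g/p_{\hat g})|\le C\rho_k(1+u^2+a^2/v)$. Since $\dH^2\le\int(p_g+p_{\hat g})\log^2(p_g/p_{\hat g})$, replacing the law of $X^g_U$ by that of $X_U^{\hat g}$ costs $O_\prec(\rho_k)$ in Hellinger distance.

After this replacement only the mean of $R$ depends on $\sigma$. Let $\zeta$ be the standardized residual of $R$ under $Q_0^R$, and define $\xi^R$ by
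$$\langle\xi^R,h\rangle_k=\sqrt{sM/2}\;\frac{Th(X_U^{\hat g})}{(1+\hat g(X_U^{\hat g}))^{1/2}}\;\zeta .$$
Property (i) follows from \eqref{eq:T}. Property (ii) is the first-order expansion of a Gaussian shift, whose remainder is $O(M\rho_k^2)$.

Finally, $X^{\hat g}_t-X^0_t\prec\sqrt\tau$. By \eqref{eq:T}, this gives $|Th(X_t^{\hat g})-Th(X^0_t)|\prec\sqrt{K\tau}\,|h|_k$. Since $MK\tau\le1$ and $\sqrt M\|\hat g\|_\infty\prec1$, relation \eqref{eq:common} also holds for $A=R$. This proves (iii).
\end{proof}

\subsection{Proof of Lemma \ref{l:gauss}}
\begin{proof}
We may work in finite dimension. For nonnegative matrices $A$ and $B$, the integral representation of $\sqrt{A+I}-\sqrt{B+I}$ and the bound $\|\sqrt{A+I}-\sqrt A\|\le1$ give
\begin{equation}\label{eq:res}
|(\sqrt A-\sqrt B)h|\le2|h|+\int_1^\infty\sqrt r\,\big|(A+r)^{-1}(A-B)(B+r)^{-1}h\big|\,dr .
\end{equation}

(i) By scaling, let $\mathsf b=1$.

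\emph{Embedding.} We follow Dubins \cite{Dub}. Reveal successively whether $\xi_j$ takes its first value, its second value, and so on. The conditional means form a martingale with two-point steps in the unit ball. Realize each step by running a scalar Brownian motion $W^j$ along the corresponding segment. This produces independent martingales
$$\xi_j(t)=\int_0^te_j\,dW^j,\qquad|\xi_j(t)|\le1,\qquad|e_j(t)|=1_{\{t<T_j\}},$$
whose terminal values have the laws of the $\xi_j$. Since $|\xi_j(t)|^2-t\wedge T_j$ is a martingale, the conditional expectation of $(T_j-t)^+$ at time $t$ is at most $1$. Hence $\P(T_j>t)\le2^{1-t/2}$.

The terminal values are sufficient. We may thus regard $P_h$ as the measure on Wiener space with density $\prod_j(1+\langle\xi_j(\infty),h\rangle)$. Under $P_h$ the $W^j$ are independent, with drifts $\langle e_j,h\rangle/(1+\langle\xi_j(t),h\rangle)$.

\emph{A Gaussian shift on the same space.} Put $A_t=\sum_je_j(t)\otimes e_j(t)$ and $\bar A_t=\E_0A_t$, so that $\int_0^\infty\bar A_t\,dt=\Sigma$. Add as many independent Brownian coordinates as the dimension, and let $W$ be the whole vector. By polar decomposition, there are predictable linear isometries $O_t$ such that
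$$O_t\sqrt{A_t}\,h=\big((\langle e_j(t),h\rangle)_{j\le q},\,0\big)\qquad\text{for all }h .$$
Under $P_0$, the process $\tilde W=\int O^*dW$ is a Brownian motion. Define
$$dP_h^*=\exp\Big(\Big\langle\int_0^\infty\sqrt{\bar A_t}\,d\tilde W_t,\,h\Big\rangle-\frac12\langle\Sigma h,h\rangle\Big)\,dP_0 .$$
The integral in the exponent is sufficient for $(P_h^*)$ and has law $N_h^\Sigma$. It is therefore enough to bound the Kullback--Leibler divergence of $P_h$ from $P_h^*$. Under $P_h^*$ the drift of $W$ is $O_t\sqrt{\bar A_t}\,h$. By Girsanov's theorem the divergence is at most
\begin{equation}\label{eq:kl}
\int_0^\infty\E_h\big|(\sqrt{A_t}-\sqrt{\bar A_t})h\big|^2dt+C|h|^2\langle\Sigma h,h\rangle .
\end{equation}

\emph{The integrand.} Fix $t$, drop it from the notation, and put $B=\E_hA$. Then $\|B\|\le q$ and $-|h|\bar A\le B-\bar A\le|h|\bar A$. By independence, $\E_h|(A-B)v|^2\le\langle Bv,v\rangle$ for every deterministic $v$. We take $v=(B+r)^{-1}h$ in \eqref{eq:res} and obtain
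$$\big(\E_h|(\sqrt A-\sqrt B)h|^2\big)^{1/2}\le2|h|+|h|\int_1^\infty\min(r^{-1},\sqrt q\,r^{-3/2})\,dr\le C\log(2q)\,|h| .$$
Next write $B-\bar A=\sqrt{\bar A}\,Z\sqrt{\bar A}$ with $\|Z\|\le|h|$. Since $\bar A\le2B$, we have $\|(B+r)^{-1}\sqrt{\bar A}\|\le C\min(r^{-1/2},\sqrt q/r)$. Then \eqref{eq:res} gives
$$|(\sqrt B-\sqrt{\bar A})h|\le2|h|+C\log(2q)\,|h|\,|\sqrt{\bar A}\,h| .$$
We use these two bounds for $t\le4\log(2q)$. For larger $t$, the integrand in \eqref{eq:kl} is at most $Cq2^{-t/2}|h|^2$. Integrating in $t$ proves (i).

(ii) By scaling, let $a=1$. For $r\ge1$,
$$|\langle(\Sigma-\Sigma')h,h\rangle|\le|h|\,(2|\sqrt\Sigma h|+|h|)\le2r^{-1/2}\langle(\Sigma+r)h,h\rangle .$$
Also $\Sigma+r\le3(\Sigma'+r)$. Hence $\|(\Sigma+r)^{-1}(\Sigma-\Sigma')(\Sigma'+r)^{-1}\|\le Cr^{-3/2}$. The same norm is at most $C(1+\|\Sigma\|)r^{-2}$. Inserting the smaller of these two bounds in \eqref{eq:res} completes the proof.
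\end{proof}

\end{document}
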